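\documentclass{amsart}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
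\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Abel--Jacobi images of toric cycles in arbitrary even weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quadratic extension of a totally real field gives rise to toric cycles on quaternionic Shimura varieties. In the middle dimension, their homology classes are computed by the Waldspurger formula. One dimension lower they have Abel--Jacobi images. Following Darmon, one expects these to come from algebraic cycles, although the toric cycles themselves are not algebraic in general.

We prove this for genus characters and for Hilbert newforms of any even weight, parallel or not, that have trivial central character and occur on a Shimura curve. The Abel--Jacobi image is a multiple of that of a Heegner cycle attached to another quadratic extension. The proof rests on a symmetry of linking numbers of toric cycles under permutations of four quadratic twists.
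\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $\Pi$ be the automorphic representation of $\PGL_2(\A)$ generated by a Hilbert newform of even weight $\underline k$. Two distinct quadratic Hecke characters $\omega_0,\omega_1$ of $F$, one of which may be trivial, determine a quadratic extension $K=K_{01}$, cut out by $\omega_0\omega_1$, and a \emph{genus character} $\chi=\omega_0\circ\N_{K/F}$. Every ring class character of order at most two has this form, and
\[
L(s,\Pi,\chi)=L(s,\Pi\otimes\omega_0)\,L(s,\Pi\otimes\omega_1).
\]
Let $B\supset K$ be a quaternion algebra split at $r$ real places, and let $Y$ be its Shimura variety. If these are exactly the real places that split in $K$, the units of $K$ sweep out a cycle of real dimension $r$ on $Y$. Molina's Waldspurger formula in higher cohomology \cite{Mo} expresses the square of its pairing with the $\Pi$-part of $H^r(Y)$ in terms of $L(1/2,\Pi,\chi)$.

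The corresponding construction in rank one is much less understood. Suppose that $K$ is complex at exactly one of the $r$ places. The toric cycle then has dimension $r-1$. Its $\Pi$-part bounds a chain, and integration of automorphic forms over this chain gives an Abel--Jacobi class. For $r=1$ the field $K$ is CM, and one obtains the class of a Heegner point or, in higher weight, of a Heegner cycle \cite{Sc,Be,Di}. For $r>1$ the cycle is a union of real tori with no evident algebraic meaning. Darmon and Logan \cite{DL} conjectured nevertheless that in weight two the construction yields algebraic points on elliptic curves. Their conjecture was extended to all $K$ and $B$ by G\"artner \cite{Ga}; see also \cite{GMM}.

For the $p$-adic version of this construction \cite{Da}, the case of genus characters over $\Q$ is a theorem of Bertolini and Darmon \cite{BD}. It was extended to the higher weight Darmon cycles of \cite{RS} in \cite{Se,GSS}. These proofs move the weight in a $p$-adic family, which has no counterpart at a real place. A comparison of archimedean Darmon points with Heegner points was proposed for $\Q$-curves in \cite{DRZ}, but we know of no published proof of such a comparison in any weight. In this paper we establish one in all even weights, under the following hypothesis.

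\begin{assumption}\label{ass}
Either $d$ is odd, or $\Pi_v$ is square-integrable at some finite place $v$. Equivalently, $\Pi$ occurs on a Shimura curve over $F$.
\end{assumption}

Fix a real place $\sigma$. We call $(\omega_0,\omega_1)$ a \emph{Darmon pair} if $K_{01}$ is complex at $\sigma$ and the root numbers of $\Pi\otimes\omega_0$ and $\Pi\otimes\omega_1$ are $-1$ and $+1$ respectively. Up to order, these are the only pairs with a possibly non-zero Abel--Jacobi class, and the local root numbers determine $B$ (lemma \ref{signs}). The cohomology of $Y$ contains a two-dimensional $\Qb$-vector space $M_{01}$ attached to $\Pi$, with a Hodge structure defined by the variable at $\sigma$. The toric cycle gives a class
\[
y_{01}\in M_{01}^\vee\otimes_\Q\R/\Q
\]
in the corresponding intermediate Jacobian, well defined up to $\Qb^\times$ (see \S\ref{AJsec}). The tensor product is over $\Q$, so $y_{01}$ records the integrals of all Galois conjugates of the newform. When $K_{01}$ is CM, $M_{01}$ is the Hodge structure of $\Pi$ in the cohomology of a Shimura curve, and $y_{01}$ is the Abel--Jacobi image of a Heegner cycle.

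\begin{theorem}\label{main}
Suppose that assumption \ref{ass} holds, and let $(\omega_0,\omega_1)$ be a Darmon pair. There are infinitely many quadratic characters $\omega_2$ such that $K_{02}$ is CM and $L(1/2,\Pi\otimes\omega_2)\neq0$. For any of them:
\begin{enumerate}
\item If $L(1/2,\Pi\otimes\omega_1)=0$, then $y_{01}=0$.
\item If $L(1/2,\Pi\otimes\omega_1)\neq0$, there is an isomorphism of Hodge structures $M_{01}\simeq M_{02}$ which identifies $y_{01}$ with the Abel--Jacobi image $y_{02}$ of the Heegner cycle.
\end{enumerate}
\end{theorem}

There is no restriction on the level, on the Hecke field, or on the conductors of the characters. The theorem also has content when $K_{01}$ is itself CM.

\begin{corollary}\label{GKZ}
Fix $\omega_0$. As $(\omega_0,\omega_1)$ runs over the Darmon pairs with $K_{01}$ a CM field, the Hodge structures $M_{01}$ on the various Shimura curves can be identified so that the Abel--Jacobi images of the Heegner cycles span a $\Qb$-vector space of dimension at most one.
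\end{corollary}

In weight two over $\Q$ this is part of the theorem of Gross, Kohnen and Zagier \cite{GKZ}. In higher weight their argument would require the non-degeneracy of a height pairing, which is not known. Numerical evidence over $\Q$ was given by Hopkins \cite{Ho}.

To prove the theorem we introduce a fourth character $\omega_3$. Write $Z_{ij}$ for the toric cycle attached to $(\omega_i,\omega_j)$. We arrange that $Z_{23}$ and $Z_{13}$ have the middle dimension, so that the formula of \cite{Mo} tells us when they are non-zero in homology. We then prove an identity of the shape
\[
\mathrm{link}(Z_{01},h\,Z_{23})=\mathrm{link}(Z_{02},h\,Z_{13})
\]
for all Hecke operators $h$. Its two sides are computed on varieties whose dimensions differ in general. Modulo intersection numbers, the $\Pi$-parts of the two sides are $y_{01}$ and $y_{02}$ evaluated on the duals of $Z_{23}$ and $Z_{13}$. The identity holds term by term, because both sides are sums of Dirichlet coefficients of a single two-dimensional representation that is dihedral in two ways. At a real place other than $\sigma$, an intersection number of geodesics is matched with a matrix coefficient of a compact group.

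This is a comparison of relative trace formulas in the sense of Jacquet \cite{Ja}. The description of double cosets by a biquadratic field comes from \cite{GKZ}, and we use it in the form given by Howard and Shnidman \cite{HS}. The same comparison provides the isomorphism of Hodge structures (proposition \ref{oda}). That isomorphism is a period relation of the type conjectured by Oda \cite{Od}. For elliptic curves of non-square conductor, Guitart and Molina \cite{GM} obtained it for $\PGL_2$, and for general $B$ up to the square root of a rational number.

Theorem \ref{main} does not settle Darmon's conjecture. It says nothing about ring class characters of higher order, or about forms that violate assumption \ref{ass}. In weight greater than two we also do not prove that $L'(1/2,\Pi,\chi)\ne0$ implies $y_{01}\neq0$. The theorem reduces this to the same question for Heegner cycles.

\subsection{Notation}

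We write $\A$ and $\A^\infty$ for the adeles and finite adeles of $F$, and $\tau$ always denotes a real place. For each character $\omega_i$ we fix $\Delta_i\in F^\times$ such that $\omega_i$ corresponds to $F(\sqrt{\Delta_i})$. For $\omega_i\ne\omega_j$ we put
\[
K_{ij}=F[e_{ij}],\qquad e_{ij}^2=\Delta_i\Delta_j,\qquad T_{ij}=K_{ij}^\times/F^\times,\qquad \chi_{ij}=\omega_i\circ\N=\omega_j\circ\N .
\]
For a quaternion algebra $B$, let $G=B^\times/F^\times$, let $\Sigma_B$ be the set of split real places, and let $r=\#\Sigma_B$. We always have $\sigma\in\Sigma_B$. Put $\epsilon(B_v)=1$ if $B_v$ is split and $\epsilon(B_v)=-1$ otherwise. For a quadratic character $\omega$, put
\[
L(\omega)=L(1/2,\Pi\otimes\omega),\qquad \epsilon_v(\omega)=\omega_v(-1)\,\epsilon(1/2,\Pi_v\otimes\omega_v),\qquad \epsilon(\omega)=\prod_v\epsilon_v(\omega).
\]
Thus $\epsilon(\omega)$ is the root number of $\Pi\otimes\omega$, and $\epsilon_\tau(\omega_i)=(-1)^{k_\tau/2}\sgn\tau(\Delta_i)$.

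The letter $\iota$ denotes an embedding $\Qb\hookrightarrow\C$. We fix one of them in order to index $\underline k$ by the embeddings $\nu:F\hookrightarrow\Qb$ and to regard the Hecke eigenvalues of $\Pi$ as elements of $\Qb$. We identify $\cR=\Qb\otimes_\Q\C$ with the ring of locally constant complex functions of $\iota$. It contains $\Qb$ through $a\mapsto(\iota a)_\iota$, and $\cR/\Qb=\Qb\otimes_\Q\C/\Q$.

\subsection{Haar measures}

At finite places we use Haar measures giving rational volume to compact open subgroups. On $K_v^\times/F_v^\times$, the image of $\cO_{K_v}^\times$ has volume one. For a finite set $S$ of finite places, $\cH^S$ denotes the spherical Hecke algebra of $\PGL_2$ away from $S$, with rational coefficients. It is formed with the measure giving volume one to each $\PGL_2(\cO_v)$.

\subsection{Finite dimensional representations}\label{reps}

Let $B^0\subset B$ be the space of elements of trace zero, and put $n_\nu=k_\nu/2-1$. Let $V_\nu$ be the irreducible quotient of dimension $k_\nu-1$ of $\mathrm{Sym}^{n_\nu}(B^0\otimes_{F,\nu}\Qb)$. Then $V=\bigotimes_\nu V_\nu$ is a model of the representation $V(\underline k-2)$ of \cite{Mo}.

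For $u\in B^0\otimes_{F,\nu}\Qb$ with $u^2=1$, let $\mathbf v(u)\in V_\nu$ be the image of $u^{n_\nu}$. It spans the line fixed by the centralizer of $u$. We normalize the invariant bilinear form on $V_\nu$ so that
\begin{equation}\label{legendre}
\langle \mathbf v(u),\mathbf v(u')\rangle=P_{n_\nu}\big(\tfrac12\Trd(uu')\big),
\end{equation}
where $P_n$ is the Legendre polynomial. We choose square roots $\sqrt{\nu\Delta_i}\in\Qb$. For $K_{ij}\subset B$ we put
\[
\mathbf v_{ij}=\bigotimes_\nu\mathbf v\Big(\frac{e_{ij}}{\sqrt{\nu\Delta_i}\sqrt{\nu\Delta_j}}\Big)\in V .
\]
For each $\iota$, the space $\iota V=V\otimes_{\Qb,\iota}\C$ is a tensor product of representations of the groups $G(F_\tau)$. The factor at $\tau$ comes from the $\nu$ with $\iota\nu=\tau$.

\section{Fundamental classes}

\subsection{Toric cycles}\label{cycles}

For $\tau\in\Sigma_B$, let $X_\tau=\{J\in B_\tau:J^2=-1\}$. This is a union of two hyperbolic planes, with complex structure given at $J$ by left multiplication by $J$. The group $G(F_\tau)$ acts holomorphically by conjugation. This action commutes with the orientation-reversing involution $\vartheta_\tau:J\mapsto-J$. For a sufficiently small compact open subgroup $U\subset G(\A^\infty)$ we have the manifold
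\[
Y_U=G(F)\backslash X\times G(\A^\infty)/U,\qquad X=\prod_{\tau\in\Sigma_B}X_\tau,
\]
on which $V$ defines a local system. In all products over $\Sigma_B$, the factor at $\sigma$ comes first.

Let $K=K_{ij}\subset B$ be split at every $\tau\in\Sigma_B\setminus\{\sigma\}$, and drop the indices from $e$, $T$, $\chi$ and $\mathbf v$. If $K$ splits at $\tau$, the set $\{J\in X_\tau:Je=-eJ\}$ is a union of two geodesics, on which $T(F_\tau)\simeq\R^\times$ acts simply transitively. Choose a base point and an invariant orientation, and weight the two geodesics by the values of $\chi_\tau$. This gives a locally finite chain $c_\tau$. The involution $\vartheta_\tau$ acts on it as $e$ does, so
\begin{equation}\label{ctau}
a\,c_\tau=\chi_\tau(a)\,c_\tau\quad(a\in T(F_\tau)),\qquad \vartheta_\tau c_\tau=\sgn\tau(\Delta_i)\,c_\tau .
\end{equation}
If $K$ is complex at $\sigma$, let $c_\sigma$ be the point $e/\sqrt{-\sigma(e^2)}$.

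Put $c=\prod_\tau c_\tau$. For $g\in G(\A^\infty)$, the chain
\[
\int_{T(\A^\infty)}\chi(a)\,(c\otimes\mathbf v)\times\{agU\}\,da
\]
on $X\times G(\A^\infty)/U$ is $T(F)$-invariant, and its support is compact modulo $T(F)$. Its quotient by $T(F)$ pushes forward to a compact cycle $Z(g)$ on $Y_U$ with coefficients in $V$. These cycles are compatible as $U$ varies, and $Z(ag)=\chi(a)Z(g)$ for $a\in T(\A^\infty)$. We write $Z=Z_{ij}=Z(1)$.

If $K$ splits at $\sigma$, then $Z$ has dimension $r$. Up to a non-zero constant, pairing with $Z$ is then the cap product with the fundamental class and with $\chi$ studied in \cite{Mo}. If $K$ is complex at $\sigma$, then $Z$ has dimension $r-1$.

\subsection{Pairs of tori}\label{pairs}

\begin{definition}
A quadruple $(\omega_0,\omega_1,\omega_2,\omega_3)$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] the characters $\omega_0\omega_1$, $\omega_0\omega_2$, $\omega_0\omega_3$ generate a group of order $8$;
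\item[(b)] for each $\tau\neq\sigma$, exactly two of the numbers $\tau(\Delta_i)$ are positive;
\item[(c)] $\sigma(\Delta_1)$, $\sigma(\Delta_2)$ and $\sigma(\Delta_3)$ have the same sign.
\end{enumerate}
It is of \emph{type I} if $\sigma(\Delta_0)$ has the opposite sign, and of \emph{type II} otherwise. An algebra $B$ \emph{belongs} to the quadruple if it contains $K_{01}$ and $K_{23}$, and $\Sigma_B$ is the set of real places split in $K_{23}$.
\end{definition}

Fix such data. Undecorated symbols $K,e,T,\chi,c,\mathbf v,Z$ will refer to the indices $01$, and symbols with a tilde to the indices $23$. Exchanging $\omega_1$ and $\omega_2$ gives an admissible quadruple of the same type, whose objects we mark with a prime. Thus $K'=K_{02}$ and $\tilde K'=K_{13}$.

Put $\Delta=\Delta_0\Delta_1\Delta_2\Delta_3$. For $\gamma\in G$, define
\[
s(\gamma)=\tfrac12\Trd(e\,\gamma\tilde e\gamma^{-1}).
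\]
We call $\gamma$ and $s=s(\gamma)$ \emph{regular} if $s^2\neq\Delta$. By (a), every $s\in F$ is regular.

\begin{lemma}\label{orbits}
Over $F$ or a completion of $F$, a regular $s$ is a value of $s(\cdot)$ if and only if $B\simeq(\Delta_0\Delta_1,s^2-\Delta)$. Its preimage is then a single free orbit of $T\times\tilde T$.
\end{lemma}

\begin{proof}
Consider the algebra with generators $x,y$ and relations
\[
x^2=\Delta_0\Delta_1,\qquad y^2=\Delta_2\Delta_3,\qquad xy+yx=2s.
\]
The element $xy-s$ anticommutes with $x$ and has square $s^2-\Delta$, so this algebra is $(\Delta_0\Delta_1,s^2-\Delta)$. If $s(\gamma)=s$, it maps isomorphically to $B$ by $x\mapsto e$ and $y\mapsto\gamma\tilde e\gamma^{-1}$. The converse and the transitivity follow from the Skolem--Noether theorem. The action is free because $e$ and $\gamma\tilde e\gamma^{-1}$ generate $B$.
\end{proof}

The biquadratic field $E=K\otimes_F\tilde K$ acts on $B$ by $(a\otimes b)x=axb$, and $B=E\cdot1$. Let $L=F[\delta]\subset E$, where $\delta=e\otimes\tilde e$ and $\delta^2=\Delta$. For the form $\Trd(x\bar y)$, the adjoint of $m\in E$ is its conjugate $\bar m$ over $L$. Hence this form is the trace of a hermitian form for $E/L$. Its values on the diagonal give a map $q:B\to L$ with
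\[
q(mx)=\N_{E/L}(m)\,q(x),\qquad \Tr_{L/F}q(\gamma)=\Nrd\gamma,\qquad \Tr_{L/F}(\delta q(\gamma))=s(\gamma)\Nrd\gamma .
\]
In other words,
\begin{equation}\label{q}
q(\gamma)=\Nrd(\gamma)\,\xi(s(\gamma)),\qquad \xi(s)=\tfrac12(1+s/\delta).
\end{equation}
We identify $L'$ with $L$ by $\delta'=\delta$. Then
\[
E=L(\sqrt{\Delta_0\Delta_1})=L(\sqrt{\Delta_2\Delta_3}),\qquad E'=L(\sqrt{\Delta_0\Delta_2})=L(\sqrt{\Delta_1\Delta_3}).
\]

\begin{lemma}\label{dihedral}
There are unitary Hecke characters $\psi$ of $E$ and $\psi'$ of $E'$ such that $\psi$ restricts to $\chi$ and $\tilde\chi$, $\psi'$ restricts to $\chi'$ and $\tilde\chi'$, and
\[
\rho:=\Ind_E^L\psi\simeq\Ind_{E'}^L\psi'
\]
as representations of the Weil group of $L$.
\end{lemma}

\begin{proof}
Write $C_K$ for the idele class group of $K$. The compact group $C_K/C_F\times C_{\tilde K}/C_F$ embeds in $C_E/C_F$, since $C_K\cap C_{\tilde K}=C_E^{\mathrm{Gal}(E/F)}=C_F$. So $\chi\otimes\tilde\chi$ extends to a unitary character $\psi$.

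From $z/\bar z=\N_{E/K}(z)/\N_{E/\tilde K}(\bar z)$ we get
\begin{equation}\label{conj}
\psi(z)/\psi(\bar z)=\omega_0\omega_2(\N_{E/F}z)=\eta_{E'/L}(\N_{E/L}z),
\end{equation}
where $\eta_{E'/L}$ is the quadratic character of $E'/L$. By (a), this character of $C_E$ is non-trivial. Therefore $\rho$ is irreducible and $\rho\otimes\eta_{E'/L}\simeq\rho$. It follows that $\rho\simeq\Ind_{E'}^L\psi'$ for some $\psi'$.

It remains to find the restrictions of $\psi'$. The tensor induction of $\rho$ to $F$ is a sum of four lines, indexed by the pairs of embeddings of $E$ that differ on $L$. These pairs form two orbits, whose stabilizers are the Weil groups of $K$ and $\tilde K$. Each stabilizer acts on its line by $\psi$ composed with the transfer, that is, by the restriction of $\psi$. So the tensor induction is
\[
\Ind_K^F\chi\oplus\Ind_{\tilde K}^F\tilde\chi=\omega_0\oplus\omega_1\oplus\omega_2\oplus\omega_3 .
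\]
By the same argument it equals $\Ind_{K'}^F(\psi'|_{C_{K'}})\oplus\Ind_{\tilde K'}^F(\psi'|_{C_{\tilde K'}})$. The first summand is thus $\omega_i\oplus\omega_j$ with $\omega_i\omega_j=\omega_0\omega_2$. By (a) this forces $\{i,j\}=\{0,2\}$, and the second summand is $\omega_1\oplus\omega_3$. Hence $\psi'$ restricts to $\chi_{02}$ and $\chi_{13}$.
\end{proof}

\section{Cohomology of arithmetic groups and linking numbers}

\subsection{Hodge structures}\label{hodge}

We recall the following facts from \cite{MS,Ha}. The Hecke eigenvalues of $\Pi$ occur in $\varinjlim_U H^i(Y_U,V)$ only if $i=r$ and $\Pi$ has a Jacquet--Langlands transfer $\pi$ to $G$. In that case the generalized eigenspace $H_\Pi$ is the same for cohomology with compact support. Under the involutions $\vartheta_\tau$ it decomposes as
\[
H_\Pi=\bigoplus_{\lambda\in\{\pm1\}^{\Sigma_B}}H_\Pi^\lambda ,
\]
and each summand is a model over $\Qb$ of the irreducible representation $\pi^\infty$ of $G(\A^\infty)$.

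Give $\iota V$ an admissible metric, and let $\Box=dd^*+d^*d$ be the Hodge Laplacian. For $\phi\in H_\Pi$, the class $\iota\phi$ has a unique cuspidal harmonic representative $\phi^\iota$. It has degree one in each variable.

The square-integrable harmonic forms on $Y_U$ come from the discrete spectrum \cite{BG}, hence from cusp forms and one-dimensional representations. Suppose that $U$ is hyperspecial outside $S$. We denote by $h_\Pi\in\cH^S\otimes\Qb$ an operator that projects the cohomology of $Y_U$ onto its $\Pi$-part and kills the one-dimensional automorphic representations of level $U$. One operator can serve for finitely many pairs $(B,U)$.

Let $*_\sigma$ be the Hodge star in the variable at $\sigma$. It acts on harmonic forms, and so on $H_\Pi\otimes_\Q\C$. It has square $-1$, anticommutes with $\vartheta_\sigma$, and commutes with $G(\A^\infty)$ and with the other $\vartheta_\tau$. For $\kappa\in\{\pm1\}^{\Sigma_B\setminus\{\sigma\}}$, put
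\[
M(B,\kappa)=\Hom_{G(\A^\infty)}\big(\pi^\infty,\;H_\Pi^{(+,\kappa)}\oplus H_\Pi^{(-,\kappa)}\big)=\Qb\, m^+\oplus\Qb\, m^- .
\]
The eigenspaces of $*_\sigma$ define the Hodge structure on $M(B,\kappa)$. By an isomorphism of Hodge structures we mean a $\Qb$-linear isomorphism commuting with $*_\sigma$ and $\vartheta_\sigma$. The isomorphism class is determined by the period
\[
p(B,\kappa)\in\cR^\times/\Qb^\times,\qquad *_\sigma m^+=p(B,\kappa)\,m^- .
\]

\subsection{Waldspurger formulas and root numbers}\label{known}

We use three known results. Let $K=K_{ij}\subset B$, and let $\jmath\in B^\times$ anticommute with $e$.

\smallskip
\noindent\textbf{(A)} (Tunnell \cite{Tu}, Saito \cite{Sa}, Prasad \cite[theorem 4]{Pr}.) For finite $v$, the space of $(T(F_v),\chi_v)$-equivariant linear forms on $\pi_v$ has dimension at most one. It is non-zero if and only if
\begin{equation}\label{TS}
\epsilon(B_v)=\epsilon_v(\omega_i)\,\epsilon_v(\omega_j).
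\end{equation}
In that case $\jmath$ acts on it by $\omega_{i,v}(\Nrd\jmath)\,\epsilon(1/2,\Pi_v\otimes\omega_{i,v})\,\epsilon(B_v)$. For split $K_v$, the last statement is the local functional equation.

\smallskip
\noindent\textbf{(B)} (Waldspurger \cite{Wa}, Friedberg--Hoffstein \cite{FH}.) The sign $\epsilon_v(\omega)$ is independent of $\omega$ if $\Pi_v$ is a principal series, and takes both values if $\Pi_v$ is square-integrable. Given signs $\epsilon_v$, each attained locally and with product $+1$, there are infinitely many quadratic $\omega$ with $L(\omega)\ne0$ and $\epsilon_v(\omega)=\epsilon_v$ for all $v$.

\smallskip
\noindent\textbf{(C)} (The Waldspurger formula in higher cohomology \cite{Mo}.) Suppose that $\Sigma_B$ is the set of real places split in $K$. Then $Z_{ij}$ pairs non-trivially with $H_\Pi$ if and only if \eqref{TS} holds at all finite places and $L(\omega_i)L(\omega_j)\neq0$.

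\subsection{Abel--Jacobi classes}\label{AJsec}

Let $K=K_{01}\subset B$ be as in \S\ref{cycles}, and complex at $\sigma$. Let $\phi\in H_\Pi$ have level $U$. Since $\Pi$ does not occur in degree $r-1$, we can write $h_\Pi Z=\partial C$ for a chain $C$ with coefficients in $V$. We define
\[
\AJ(\phi)=\Big(\int_{\iota C}\phi^\iota\Big)_\iota\in\cR/\Qb .
\]
Changing $C$ by a cycle changes the integral by an element of $\Qb$. If $h'_\Pi Z=\partial C'$, then $h'_\Pi C$ and $h_\Pi C'$ have the same boundary, and both operators fix $\phi^\iota$. So $\AJ(\phi)$ is independent of $C$ and $h_\Pi$, and hence also of $S$ and $U$.

We obtain a $\Qb$-linear map $\AJ:H_\Pi\to\cR/\Qb$ which is $(T(\A^\infty),\chi)$-equivariant. Its values lie in $\Qb\otimes_\Q\R/\Q$, because conjugating $\iota$ conjugates the integral. Its image is independent of the embedding of $K$, since all embeddings are conjugate.

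For $r=1$, the cycle $Z$ is a sum of CM points weighted by Hodge vectors. This is the Heegner cycle with coefficients in $V$, as in \cite{Sc,Be,Di}. The forms $\phi^\iota$ are then sums of holomorphic and antiholomorphic forms, so $\AJ$ is the usual Abel--Jacobi image, written in real coordinates.

\begin{lemma}\label{signs}
Suppose that $\AJ\neq0$. Then \eqref{TS} holds for all $v\neq\sigma$, and $\epsilon(\omega_0)\epsilon(\omega_1)=-1$. Order the characters so that $\epsilon(\omega_0)=-1$. Then $\AJ$ vanishes on $H^\lambda_\Pi$ unless $\lambda=(\sgn\tau(\Delta_0))_{\tau\in\Sigma_B}$. On this summand, $\AJ(\phi)=\ell(\phi)\,x$ for some $\ell:\pi^\infty\to\Qb$ and some $x\in\cR/\Qb$.
\end{lemma}

\begin{proof}
Compose $\AJ$ with $\Qb$-linear forms on $\cR/\Qb$ and apply (A). This shows that $\AJ$ has the form $\ell(\cdot)x_\lambda$ on each $H_\Pi^\lambda$, and that \eqref{TS} holds at all finite places. By the hypothesis on $K$, \eqref{TS} holds at each $\tau\ne\sigma$ and fails at $\sigma$. Taking the product over all places gives $\epsilon(\omega_0)\epsilon(\omega_1)=-1$.

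Suppose that $x_\lambda\ne0$. By \eqref{ctau} we have $\lambda_\tau=\sgn\tau(\Delta_0)$ for $\tau\neq\sigma$. To find $\lambda_\sigma$, we translate the chain defining $Z$ by $\jmath\in G(F)$. This element inverts $T$, sends $c_\sigma$ to $\vartheta_\sigma c_\sigma$, and multiplies $\mathbf v$ by $(-1)^{\sum n_\nu}$.

For $\tau\in\Sigma_B\setminus\{\sigma\}$, write $\jmath=aJ$, with $J$ the base point of $c_\tau$ and $a\in K_\tau^\times$. The element $J$ acts on the support of $c_\tau$ by inversion, so $\jmath c_\tau=-\omega_{0,\tau}(\Nrd\jmath)c_\tau$. Therefore
\[
Z(1)=(-1)^{r-1+\sum n_\nu}\prod_{\tau\neq\sigma}\omega_{0,\tau}(\Nrd\jmath)\cdot\vartheta_\sigma Z(\jmath).
\]
We now apply $\AJ$ and use the last assertion of (A). We have
\[
(-1)^{\sum n_\nu}=(-1)^d\prod_\tau\epsilon(1/2,\Pi_\tau\otimes\omega_{0,\tau}),\qquad\prod_{v\nmid\infty}\epsilon(B_v)=(-1)^{d-r}.
\]
Moreover $\sigma(\Nrd\jmath)<0$, so that $\prod_{v\neq\sigma}\omega_{0,v}(\Nrd\jmath)=\sgn\sigma(\Delta_0)$. The outcome is
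\[
x_\lambda=-\lambda_\sigma\,\sgn\sigma(\Delta_0)\,\epsilon(\omega_0)\,x_\lambda,
\]
which gives $\lambda_\sigma=\sgn\sigma(\Delta_0)$.
\end{proof}

Conversely, a Darmon pair determines a unique algebra $B$ that is split at $\sigma$ and satisfies \eqref{TS} elsewhere. It contains $K_{01}$, and $\Pi$ transfers to it. We write $\AJ_{01}$ for the resulting map, and put $M_{01}=M(B,\kappa)$ with $\kappa_\tau=\sgn\tau(\Delta_0)$. Fix a non-zero equivariant form $\ell$ on $\pi^\infty$. The class $y_{01}$ of the introduction is defined by
\[
\AJ_{01}(m(w))=\ell(w)\,y_{01}(m),\qquad m\in M_{01},\quad w\in\pi^\infty .
\]

\subsection{Linking numbers and orbital integrals}\label{linksec}

We return to the setting of \S\ref{pairs}. Let $S$ be a finite set of finite places outside which $2$ and all $\Delta_i$ are units and $\Pi$, $B$, $\psi$ are unramified. For finite $v\notin S$, choose a maximal order $R_v\subset B_v$ containing $e$, and $\gamma_v\in B_v^\times$ with $\gamma_v\tilde e\gamma_v^{-1}\in R_v$. For almost all $v$ we take $\gamma_v=1$, and $R_v$ the completion of a fixed order. Let $U_v$ be the image of $R_v^\times$ in $G(F_v)$.

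A \emph{test function} is an element of $C_c^\infty(G(\A^\infty),\Q)$ of the form
\[
f=f_S\otimes\bigotimes_{v\notin S}1_{U_v\gamma_v},
\]
where $f_S$ is supported on elements that are regular at every $v\in S$. We choose $U=U_S\prod_{v\notin S}U_v$ so that $f$ is left $U$-invariant. The constructions below are linear in $f$, and we also apply them to $h*f$ for $h\in\cH^S\otimes\Qb$.

Fix $\iota$. For $\tau\in\Sigma_B$, let $\beta_\tau$ be a Thom form of $\tilde c_\tau$, given by a fixed even bump function of the signed distance to each geodesic. Thus $\beta_\tau$ is a closed $1$-form which transforms under $\tilde T(F_\tau)$ by $\tilde\chi_\tau$, and its integrals compute intersection numbers with $\tilde c_\tau$. For $t\geq0$, put
\[
\alpha_{\tau,t}=e^{-t\Box}(\beta_\tau\otimes\tilde{\mathbf v}_\tau),\qquad
\alpha_t=\bigwedge_{\tau\in\Sigma_B}\alpha_{\tau,t}\otimes\bigotimes_{\tau\notin\Sigma_B}\tilde{\mathbf v}_\tau ,
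\]
and consider the $r$-form on $Y_U$ given by
\[
\Omega_{f,t}(x,g)=\sum_{\gamma\in G(F)/\tilde T(F)}(\gamma\alpha_t)(x)\int_{\tilde T(\A^\infty)}\iota f(g^{-1}\gamma b)\,\tilde\chi(b)\,db .
\]
The heat kernel satisfies Gaussian estimates (see \cite{Do}). Hence $\alpha_t$ and its derivatives decay faster than any exponential of the distance to $\tilde c$, uniformly for bounded $t$. The number of translates of $\tilde c$ within a given distance grows at most exponentially. So the series converges with all its derivatives, and $\Omega_{f,t}=e^{-t\Box}\Omega_{f,0}$. These forms are closed, and $\Omega_{h*f,t}=(\iota h)\,\Omega_{f,t}$.

The form $\Omega_{f,0}$ has compact support. It is a Thom form for $\iota\tilde Z_f$, where $\tilde Z_f$ is a linear combination of the cycles $\tilde Z(g)$. Indeed, $\tilde Z_f=\tilde Z(g^{-1})$ for $f=1_{Ug}$. Let $\phi_f\in H_\Pi$ be the $\Pi$-component of the Poincar\'e dual of $\tilde Z_f$. Since $\vartheta_\tau$ reverses orientation, \eqref{ctau} gives
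\begin{equation}\label{dualsign}
\phi_f\in H_\Pi^\lambda,\qquad\lambda_\tau=-\sgn\tau(\Delta_2).
\end{equation}

Put $D=d^*$ in type I and $D=*_\sigma$ in type II, and define
\[
I_f^\iota(t)=\int_{\iota Z}D\,\Omega_{f,t}.
\]

\begin{proposition}\label{spectral}
In type II, we have
\[
\int_{\iota Z}*_\sigma\phi_f^\iota=\lim_{t\to\infty}I^\iota_{h_\Pi*f}(t).
\]
In type I, suppose that $s\neq0$ on the support of $f$ at some place of $S$. If the bump function has sufficiently small support, then
\[
\AJ(\phi_f)=-\Big(\int_0^\infty I^\iota_{h_\Pi*h_\Pi*f}(t)\,dt\Big)_\iota\quad\text{in }\cR/\Qb .
\]
\end{proposition}

\begin{proof}
Write $\Omega_t=\Omega_{h_\Pi*f,t}$. By the spectral theorem and elliptic regularity, $\Omega_t$ converges to the harmonic projection of $\Omega_0$, smoothly on compact sets. By the choice of $h_\Pi$, this limit is a cusp form whose class lies in $\iota H_\Pi$. It has the same Poincar\'e pairing as $\Omega_0$ with every cuspidal harmonic form, so it equals $\phi_f^\iota$. This proves the first assertion.

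In type I, write $h_\Pi Z=\partial C$. By Stokes' theorem,
\[
\frac{d}{dt}\int_{\iota C}\Omega_t=-\int_{\iota C}dd^*\Omega_t=-I^\iota_{h_\Pi*h_\Pi*f}(t).
\]
It remains to show that $(\int_{\iota C}\Omega_0)_\iota$ lies in $\Qb$. The point $c_\sigma$ lies on $\gamma\tilde c_\sigma$ only if $s(\gamma)=0$. Since $h_\Pi$ acts away from $S$, the compact cycles $h_\Pi Z$ and $\tilde Z_{h_\Pi*f}$ are therefore disjoint. For a bump function of small support, $\Omega_0$ vanishes near $\partial C$. Then $\int_{\iota C}\Omega_0$ is the image under $\iota$ of the intersection number $C\cdot\tilde Z_{h_\Pi*f}\in\Qb$.
\end{proof}

We next unfold $I^\iota_f(t)$. For factorizable $f$ and regular $\gamma\in G(F_v)$, define
\[
O_v(\gamma)=
\begin{cases}
\int_{T(F_v)\times\tilde T(F_v)}f_v(a^{-1}\gamma b)\,\chi_v(a)\tilde\chi_v(b)\,da\,db,&v\nmid\infty,\\
1,&v=\tau\notin\Sigma_B,\\
c_\tau\cdot\gamma\tilde c_\tau,&v=\tau\in\Sigma_B\setminus\{\sigma\},\\
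\int_{c_\sigma}\langle\mathbf v_\sigma,\gamma D\alpha_{\sigma,t}\rangle,&v=\sigma .
\end{cases}
\]
In all cases $O_v(a\gamma b)=\chi_v(a)\tilde\chi_v(b)O_v(\gamma)$. For rational-valued $f$, only $O_\sigma$ depends on $\iota$ and $t$. Put also
\[
P^\iota(s)=\prod_{\iota\nu\neq\sigma}\iota P_{n_\nu}\Big(\nu(s)\Big/\prod_{i=0}^3\sqrt{\nu\Delta_i}\Big).
\]
This function is symmetric in the four characters.

\begin{lemma}\label{unfold}
For rational-valued factorizable $f$,
\[
I_f^\iota(t)=\sum_{\gamma\in T(F)\backslash G(F)/\tilde T(F)}P^\iota(s(\gamma))\prod_vO_v(\gamma).
\]
\end{lemma}

\begin{proof}
All orbits are free by lemma \ref{orbits}. So the integral unfolds to a sum over double cosets of $\prod_{v\nmid\infty}O_v(\gamma)\int_c\langle\mathbf v,\gamma D\alpha_t\rangle$. In type I, the terms of $d^*\alpha_t$ in which $d^*$ acts at some $\tau\ne\sigma$ have degree one at $\sigma$, and they vanish on $c$. So in both types the last integral is a product over the real places.

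Let $\tau\in\Sigma_B\setminus\{\sigma\}$. Since $\gamma$ is regular, the geodesics in $c_\tau$ and $\gamma\tilde c_\tau$ have no common endpoint. The vector $\mathbf v_\tau$ has constant norm along $c_\tau$. Moreover,
\[
\alpha_{\tau,t}-\alpha_{\tau,0}=-d\int_0^td^*\alpha_{\tau,u}\,du
\]
is the differential of a section that decays away from $\tilde c_\tau$. Hence the factor at $\tau$ is independent of $t$, and equals $(c_\tau\cdot\gamma\tilde c_\tau)\langle\mathbf v_\tau,\gamma\tilde{\mathbf v}_\tau\rangle$. By \eqref{legendre}, the product of the pairings $\langle\mathbf v_\tau,\gamma\tilde{\mathbf v}_\tau\rangle$ over all $\tau\neq\sigma$ is $P^\iota(s(\gamma))$.
\end{proof}

\subsection{Exchanging two characters}

The next two results use the local computations of \S\ref{local}.

\begin{proposition}\label{exchange}
Let $f$ be a factorizable test function. Suppose that, for each $v\in S$, the Hilbert symbol $(\Delta_0\Delta_2,s^2-\Delta)_v$ is constant on the support of $f_v$. Then one of the following holds.
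\begin{enumerate}
\item $I^\iota_{h*f}(t)=0$ for all $h\in\cH^S$, all $\iota$ and $t$, and every bump function.
\item There are an algebra $B'$ belonging to $(\omega_0,\omega_2,\omega_1,\omega_3)$, split at the finite places outside $S$, and a test function $f'$ on $G'(\A^\infty)$, such that
\[
I^\iota_{h*f}(t)=I'^{\,\iota}_{h*f'}(t)
\]
for all $h\in\cH^S$, all $\iota$ and $t$, and every bump function. At each $v\in S$, every value of $s$ on the support of $f'$ is also taken on the support of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
By linearity we may take $h$ factorizable. For a regular $s\in F_v$, choose $\gamma\in B_v^\times$ with $s(\gamma)=s$, write $\gamma=m\cdot1$ with $m\in E_v^\times$, and put
\[
\Phi_v(s)=\psi_v(m)\,O_v(\gamma),
\]
the orbital integral being that of $h*f$. If there is no such $\gamma$, put $\Phi_v(s)=0$. This is well defined by lemmas \ref{orbits} and \ref{dihedral}. By the Hasse principle for quaternion algebras, $s\in F$ comes from $G(F)$ if and only if it comes from every $G(F_v)$. Since $\psi$ is trivial on $E^\times$, lemma \ref{unfold} becomes
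\begin{equation}\label{sum}
I^\iota_{h*f}(t)=\sum_{s\in F}P^\iota(s)\prod_v\Phi_v(s).
\end{equation}

If $\prod_{v\neq\sigma}\Phi_v(s)=0$ for all $s$ and $h$, then (1) holds. Otherwise, choose $s_0$ for which this product is non-zero for some $h$, and put $B'=(\Delta_0\Delta_2,s_0^2-\Delta)$. By the proof of lemma \ref{orbits}, it contains $K'$ and $\tilde K'$. In particular it splits at $\sigma$. For $\tau\neq\sigma$, lemma \ref{real} gives $\tau(s_0^2-\Delta)<0$. So $B'$ splits at $\tau$ exactly when $K'$ does, or equivalently when $\tilde K'$ does. Thus $B'$ belongs to the exchanged quadruple. By lemma \ref{unram} it splits at all finite $v\notin S$.

Let $v\in S$. The function $\Phi_v$ is locally constant, with compact support in the regular set. By the hypothesis on Hilbert symbols, every point of this support comes from $G'(F_v)$. On the regular set of $G'(F_v)$, the map $s$ is a submersion whose fibres are free orbits. Hence there is $f'_v\in C_c^\infty(G'(F_v),\C)$, supported over the support of $\Phi_v$, with $\Phi'_v=\Phi_v$.

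At every other place, lemmas \ref{unram}, \ref{real} and \ref{sigma} give $\Phi_v=C_v\Phi'_v$. The constants $C_v\in\C^\times$ are independent of $s$, $h$, $\iota$, $t$ and the bump function, and almost all of them are $1$. We absorb their product in $f'_S$. Then \eqref{sum} agrees term by term with the corresponding sum for $f'$.

It remains to make $f'$ rational-valued. Let $\gamma\in G(F)$ and $\gamma'\in G'(F)$ have the same invariant $s$. By lemma \ref{sigma} we have $O_\sigma(\gamma)=\pm O'_\sigma(\gamma')$, with a sign independent of $\iota$, $t$ and the bump function. Unless $P^\iota(s)O_\sigma(\gamma)$ vanishes identically, we may cancel it from the two terms. What remains equates a rational number with a rational linear combination of values of $f'_S$. The same is true, with one side zero, when $s$ comes from only one of the two groups. These equations are preserved if we compose $f'_S$ with a $\Q$-linear projection $\C\to\Q$.
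\end{proof}

\begin{lemma}\label{choice}
Suppose that $\tilde Z$ pairs non-trivially with $H_\Pi$. Let $\ell$ be a non-zero $(T(\A^\infty),\chi)$-equivariant form on $\pi^\infty$, viewed on the summand \eqref{dualsign}. For $S$ large enough there is a function $f$ as in proposition \ref{exchange} such that $\ell(\phi_f)\neq0$, and such that $s\neq0$ on the support of $f$ at some place of $S$.
\end{lemma}

\begin{proof}
The map $f\mapsto\phi_f$ is defined on all of $C_c^\infty(G(\A^\infty))$. It is non-zero, equivariant for left translation, and $(\tilde T(\A^\infty),\tilde\chi)$-equivariant on the right. So $\phi_f=\pi(f)\tilde\ell$ for a non-zero equivariant form $\tilde\ell$ on the contragredient of $\pi^\infty$.

By (A), both $\ell$ and $\tilde\ell$ are products of local forms. Enlarge $S$ so that, outside $S$, we have $\gamma_v=1$ and the local forms are non-zero on the $U_v$-fixed vectors. Let $S$ also contain a place inert in $K$. Then $\ell(\phi_f)$ is a non-zero multiple of $\prod_{v\in S}\ell_v(\pi_v(f_v)\tilde\ell_v)$.

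Choose the $f_v$ by lemma \ref{regular}, avoiding $s=0$ at the inert place. Split each $f_v$ into two parts according to the value of the Hilbert symbol, and keep a part whose local factor is non-zero.
\end{proof}

\subsection{Comparison with Heegner cycles}

Quadruples of type II compare the Hodge structures.

\begin{proposition}\label{oda}
Let $B$ and $B''$ be quaternion algebras to which $\Pi$ transfers, with $\sigma\in\Sigma_B$ and $\Sigma_{B''}=\{\sigma\}$. Then $M(B,\kappa)\simeq M(B'')$ as Hodge structures, for every $\kappa$.
\end{proposition}

\begin{proof}
By (B) there is $\omega_0$ with $L(\omega_0)\ne0$ and $\sgn\tau(\Delta_0)=\kappa_\tau$ for $\tau\in\Sigma_B\setminus\{\sigma\}$. Indeed, the sign at $\sigma$ can be used to adjust the root number. Again by (B), choose $\omega_1,\omega_2,\omega_3$ with non-zero central values, satisfying (a), and such that for all $v$
\[
\epsilon_v(\omega_1)=\epsilon_v(\omega_0)\epsilon(B_v),\qquad
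\epsilon_v(\omega_2)=\epsilon_v(\omega_0)\epsilon(B''_v),\qquad
\epsilon_v(\omega_3)=\epsilon_v(\omega_2)\epsilon(B_v).
\]
The quadruple is admissible of type II, and $B$ belongs to it. By (C), both $Z$ and $\tilde Z$ pair non-trivially with $H_\Pi$.

Choose $f$ by lemma \ref{choice}, with $\ell$ the form on $\pi^\infty$ defined by $Z$. By \eqref{ctau} and \eqref{dualsign}, $*_\sigma\phi_f$ lies in the summand on which $Z$ is non-zero. Therefore
\[
\Big(\int_{\iota Z}*_\sigma\phi^\iota_f\Big)_\iota\in\Qb^\times\,p(B,\kappa)^{n},\qquad n=-\sgn\sigma(\Delta_2).
\]
By propositions \ref{spectral} and \ref{exchange}, this non-zero element equals $(\int_{\iota Z'}*_\sigma\phi^\iota_{f'})_\iota$ for some $B'$ and $f'$. In particular $Z'=Z_{02}$ pairs non-trivially with the $\Pi$-part of the cohomology, so $B'\simeq B''$ by (C). Since $\sigma(\Delta_1)$ and $\sigma(\Delta_2)$ have the same sign, the same element lies in $\Qb^\times p(B'')^n$. Hence the two periods agree.
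\end{proof}

Quadruples of type I compare the Abel--Jacobi classes.

\begin{proposition}\label{inclusion}
Let $(\omega_0,\omega_1)$ and $(\omega_0,\omega_2)$ be distinct Darmon pairs. Suppose that no real place splits in both $K_{01}$ and $K_{02}$, that $L(\omega_2)\neq0$, and that $\AJ_{01}\neq0$. Then $L(\omega_1)\neq0$, and $\AJ_{01}$ and $\AJ_{02}$ have the same image in $\cR/\Qb$.
\end{proposition}

\begin{proof}
Let $B$ be the algebra of $(\omega_0,\omega_1)$. By (B) there is $\omega_3\notin\{\omega_0,\omega_1,\omega_2,\omega_0\omega_1\omega_2\}$ with
\[
L(\omega_3)\neq0,\qquad\epsilon_v(\omega_3)=\epsilon_v(\omega_2)\epsilon(B_v)\quad\text{for all }v.
\]
For $\tau\neq\sigma$ we then have $\tau(\Delta)>0$, and by hypothesis the four numbers $\tau(\Delta_i)$ do not all have the same sign. So the quadruple is admissible of type I, and $B$ belongs to it. By (C), $\tilde Z$ pairs non-trivially with $H_\Pi$.

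At every place of $\Sigma_B$, the elements $\Delta_0$ and $\Delta_2$ have opposite signs. So the summand \eqref{dualsign} is the one singled out in lemma \ref{signs}, on which $\AJ_{01}=\ell(\cdot)x$ with $x\neq0$. Choose $f$ by lemma \ref{choice}, so that $\AJ_{01}(\phi_f)\neq0$. By proposition \ref{spectral}, this excludes the first case of proposition \ref{exchange}.

Take $B'$ and $f'$ as in the second case. Choose $h_\Pi$, and then the bump function, so that they serve for both algebras. Proposition \ref{spectral} gives
\[
0\neq\ell(\phi_f)\,x=\AJ_{01}(\phi_f)=\AJ'(\phi_{f'}),
\]
where $\AJ'$ is the Abel--Jacobi map of $K_{02}\subset B'$. By lemma \ref{signs}, $B'$ is the algebra of $(\omega_0,\omega_2)$, and the image of $\AJ'=\AJ_{02}$ is a line. This line is $\Qb x$.

Finally, $\phi_{f'}\neq0$, so $Z_{13}$ pairs non-trivially with the $\Pi$-part of the cohomology. By (C), $L(\omega_1)\neq0$.
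\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Start with the signs $\epsilon_v(\omega_0)$, whose product is $-1$. Change them at all real places and, if $d$ is even, at one finite place where $\Pi_v$ is square-integrable. The new signs have product $+1$. So (B) gives infinitely many $\omega_2$ with $K_{02}$ a CM field and $L(\omega_2)\neq0$.

Fix any such $\omega_2$. We may assume that $\omega_2\ne\omega_1$. No real place splits in $K_{02}$, so proposition \ref{inclusion} gives (1).

Suppose that $L(\omega_1)\neq0$. Then proposition \ref{inclusion} applies with the two pairs in either order. Hence $\AJ_{01}$ and $\AJ_{02}$ have the same image, which has dimension at most one. By proposition \ref{oda} there is an isomorphism of Hodge structures $M_{01}\simeq M_{02}$. By lemma \ref{signs}, both $y_{01}$ and $y_{02}$ vanish on the line where $\vartheta_\sigma$ acts by $-\sgn\sigma(\Delta_0)$. On the other line they have the same image, so they differ by a factor in $\Qb^\times$. Rescaling the isomorphism gives (2).
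\end{proof}

Corollary \ref{GKZ} follows by comparing every pair with one fixed $(\omega_0,\omega_2)$, using proposition \ref{oda} for the pairs with $L(\omega_1)=0$. Assumption \ref{ass} is automatic here, since the algebra of a CM Darmon pair defines a Shimura curve.

\begin{remark}
Suppose that $\Pi$ comes from an elliptic curve $A/F$. All cycles and cohomology groups above are then defined over $\Q$. The periods and the integrals of rational classes lie in $1\otimes\R\subset\cR$. Two elements of $1\otimes\R$, or of $1\otimes\R/\Q$, that are proportional over $\Qb$ are proportional over $\Q$. So the isomorphism of theorem \ref{main} can be taken rational. It identifies the complex torus of \cite{DL,Ga} with $A\times_{F,\sigma}\C$ up to isogeny, and the Darmon point attached to $\chi$ with a rational multiple of a Heegner point.
\end{remark}

\section{Local theory}\label{local}

We keep the notation $\Phi_v$ from the proof of proposition \ref{exchange}. At a finite place, $\cO$ is the ring of integers of $F_v$ and $\varpi$ is a uniformizer.

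\subsection{Unramified places}

Let $v\notin S$ be finite. Let $h_n$ be the characteristic function of the image in $G(F_v)$ of $\{x\in R_v:\mathrm{ord}_v\Nrd x=n\}$. These functions span the spherical Hecke algebra. For a fractional ideal $\mathfrak b$ of $L_v$, put
\[
a_\rho(\mathfrak b)=\sum_{\mathfrak a\subset\cO_{E_v},\ \N_{E/L}\mathfrak a=\mathfrak b}\psi_v(\mathfrak a).
\]
These are the Dirichlet coefficients of the Euler factors of $\rho$ at the places above $v$. So they are also given by the same formula with $(E',\psi')$ in place of $(E,\psi)$.

\begin{lemma}\label{unram}
For $f_v=h_n*1_{U_v\gamma_v}$, we have
\[
\Phi_v(s)=b_v\,a_\rho(\varpi^n\xi(s)\cO_{L_v}),
\]
where $b_v\in\C^\times$ is independent of $n$ and $s$, and equals $1$ for almost all $v$. If the right-hand side is non-zero, then
\[
(\Delta_0\Delta_1,s^2-\Delta)_v=(\Delta_0\Delta_2,s^2-\Delta)_v=1 .
\]
\end{lemma}

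\begin{proof}
Write $\xi=\xi(s)$. The extensions $E_v/L_v$ and $E'_v/L_v$ are unramified, so units of $L_v$ are norms of units. If the coefficient is non-zero, then $\varpi^n\xi$ is a norm from both. Hence $\omega_0\omega_1$ and $\omega_0\omega_2$ are trivial at $v$ on $\N_{L/F}\xi=(s^2-\Delta)/(-4\Delta)$. Since $-4\Delta$ is a unit, the last assertion follows. By lemma \ref{orbits}, the formula then holds whenever $s$ does not come from $G(F_v)$.

The lattice $\Lambda=R_v\gamma_v$ is stable under $\cO_{E_v}=\cO[e]\otimes\cO[\tilde e]$. So it is free of rank one, with generator $x_v=m_v\cdot1$, say. For almost all $v$ we can take $m_v=1$. The lattice is self-dual for the form $\Trd(x\bar y)/\Nrd\gamma_v$, so $q(x_v)/\Nrd\gamma_v$ is a unit.

Let $\gamma=m\cdot1$ have invariant $s$. Then $O_v(\gamma)$ is the sum of $\chi_v(a)\tilde\chi_v(b)$ over the elements
\[
y=a\gamma b\in\Lambda,\qquad\mathrm{ord}_v(\Nrd y/\Nrd\gamma_v)=n,
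\]
taken modulo $\cO_{K_v}^\times\times\cO_{\tilde K_v}^\times$. Write $y=zx_v$. The summand is $\psi_v(zm_v/m)$, and by \eqref{q} the ideal $z\cO_{E_v}$ has norm $\varpi^n\xi\cO_{L_v}$.

Every integral ideal with this norm occurs. Indeed, it has a generator $z$ with $q(zx_v)=\varpi^n\Nrd(\gamma_v)\xi$, and then $zx_v$ lies in the orbit of $\gamma$ by lemma \ref{orbits}. Each ideal occurs only once. Indeed, if $a\otimes b$ is a unit, then $a\cO_{E_v}=b^{-1}\cO_{E_v}$ is Galois invariant, and so is generated by a power of $\varpi$. The formula follows, with $b_v=\psi_v(m_v)$.
\end{proof}

\subsection{Functions with regular support}

\begin{lemma}\label{regular}
Let $v$ be finite. Let $\ell$ and $\tilde\ell$ be non-zero linear forms on $\pi_v$ and on its contragredient, equivariant for $(T(F_v),\chi_v)$ and $(\tilde T(F_v),\tilde\chi_v)$ respectively. Then the distribution $\mathcal D(f)=\ell(\pi_v(f)\tilde\ell)$ is non-zero on the characteristic function of some compact open set of regular elements. If $K_v$ is a field, this set can be chosen to avoid $s=0$.
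\end{lemma}

\begin{proof}
If one of the two tori is compact, the corresponding form is given by a smooth vector. Then $\mathcal D$ is a non-zero locally constant function, and it cannot vanish on a dense open set.

Suppose that both tori are split. After a translation we may assume that both are the diagonal torus of $\PGL_2(F_v)$. We view $\chi_v$ and $\tilde\chi_v$ as quadratic characters of $F_v^\times$. The regular elements are the matrices whose four entries are non-zero. Write $n(x)$ and $n^-(y)$ for the upper and lower unipotent matrices, and $w$ for the Weyl element. For characters $\mu,\tilde\mu$ of $\cO^\times$, consider
\[
\mathcal D(\mu,\tilde\mu)=\int_{\cO^\times\times\cO^\times}\mu(x)\tilde\mu(y)\,\mathcal D(n(x)n^-(y))\,dx\,dy .
\]
This makes sense because, on the big cell, $\mathcal D$ is the product of $\tilde\chi_v$ and a distribution in $(x,y)$.

By equivariance, this distribution has the form $\chi_v\tilde\chi_v(x)\,\mathcal D_1(xy)$ on $xy\neq0$. Suppose that $\mathcal D$ vanishes on the regular set. Then $\mathcal D_1$ is a multiple of the Dirac mass at $-1$. Hence $|\mathcal D(\mu,\tilde\mu)|$ takes at most one non-zero value as $\mu$ and $\tilde\mu$ vary.

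We now compute in the Kirillov model, for an additive character of conductor $\cO$. The invariant pairing is $\int\varphi(y)\varphi'(-y)\,d^\times y$. Up to a scalar, $\ell(\varphi)=\int\varphi\chi_v\,d^\times y$; this integral converges because $\pi_v$ is unitary and generic. For a character $\eta$ of $\cO^\times$ of large conductor $n$, let $\varphi_\eta$ be the function supported on $\varpi^{-n}\cO^\times$ with $\varphi_\eta(\varpi^{-n}u)=\eta(u)$.

Take $\mu=\eta^{-1}\chi_v$ and $\tilde\mu=\eta^{-1}\tilde\chi_v$. Evaluating a Gauss sum, we see that the form $\int_{\cO^\times}\mu(x)\,\ell\circ\pi_v(n(x))\,dx$ is the pairing with a multiple of $\varphi_\eta$. The absolute value of this multiple is a constant times $|\varpi|^{n/2}$. The same holds for $\tilde\mu$ and the form $w^{-1}\tilde\ell$, which is again $\tilde\chi_v$-equivariant.

For large $n$, the twist of $\pi_v$ by $\eta^{-1}$ has conductor $2n$ and trivial $L$-factor. By the local functional equation, $\pi_v(w)\varphi_\eta$ is then $\varphi_{\eta^{-1}}$ times a number of absolute value one. Therefore $|\mathcal D(\mu,\tilde\mu)|=C|\varpi|^n$, with $C>0$ independent of $n$. This contradicts the previous conclusion.
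\end{proof}

\subsection{The real places different from $\sigma$}

\begin{lemma}\label{real}
Let $\tau\neq\sigma$. The function $\Phi_\tau$ vanishes where $s^2>\tau(\Delta)$, and $\Phi_\tau=C_\tau\Phi'_\tau$ for a constant $C_\tau\in\C^\times$.
\end{lemma}

\begin{proof}
By (b) we have $\tau(\Delta)>0$. Let $\mathcal I$ be the interval $s^2<\tau(\Delta)$. If $B_\tau$ is ramified, then $O_\tau=1$, and by lemma \ref{orbits} the regular values of $s$ are exactly the points of $\mathcal I$.

If $B_\tau$ is split, all regular $s$ occur. A common point of $c_\tau$ and $\gamma\tilde c_\tau$ anticommutes with $e$ and with $\gamma\tilde e\gamma^{-1}$. So it is a real multiple of $e\gamma\tilde e\gamma^{-1}-s$, whose square is $s^2-\Delta$. Thus the two chains are disjoint for $s\notin\mathcal I$, and meet transversally at two points $\pm J$ for $s\in\mathcal I$. The involution $\vartheta_\tau$ exchanges these points and reverses the orientation of $X_\tau$. It multiplies the two chains by $\sgn\tau(\Delta_0)$ and $\sgn\tau(\Delta_2)$, which are opposite by (b). So the two points contribute equally, and $O_\tau(\gamma)=\pm2$ is locally constant.

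In both cases $\Phi_\tau$ vanishes outside $\mathcal I$, and is continuous and nowhere zero on $\mathcal I$. By \eqref{conj} we have $\psi^4=(\det\rho)^2\circ\N_{E/L}$, and $(\det\rho)^2$ is trivial on $\A^\times$. For $\gamma=m\cdot1$, formula \eqref{q} gives $\N_{E/L}m=\Nrd(\gamma)\xi(s)/q(1)$. Hence, on $\mathcal I$, the function $\Phi_\tau(s)^4$ is a constant multiple of $\det\rho_\tau(\xi(s))^2$.

The same holds for $\Phi'_\tau$, with the same $\rho$. So $\Phi_\tau/\Phi'_\tau$ is a continuous function on an interval with constant fourth power. It is therefore constant.
\end{proof}

\subsection{The place $\sigma$}

\begin{lemma}\label{sigma}
We have $\Phi_\sigma=C_\sigma\Phi'_\sigma$ for a constant $C_\sigma\in\C^\times$. If $\gamma$ and $\gamma'$ have the same regular invariant, then $O_\sigma(\gamma)=\pm O'_\sigma(\gamma')$. The constant and the sign are independent of $\iota$, $t$ and the bump function.
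\end{lemma}

\begin{proof}
By (c), the number $b=\sqrt{\sigma(\Delta_2/\Delta_1)}$ is real. Fix $\gamma_0\in B_\sigma^\times$ and $\gamma'_0\in B_\sigma'^\times$ with the same regular invariant. By the proof of lemma \ref{orbits}, there is an isomorphism of algebras $\theta:B_\sigma\to B'_\sigma$ with
\[
\theta(e)=b^{-1}e',\qquad\theta(\gamma_0\tilde e\gamma_0^{-1})=b\,\gamma'_0\tilde e'\gamma_0'^{-1}.
\]
Put $\Theta(\gamma)=\theta(\gamma\gamma_0^{-1})\gamma'_0$. This map preserves $s$ and multiplies $\Nrd$ by a constant. By \eqref{q}, it also multiplies $q$ by a constant.

The isomorphism $\theta$ identifies the symmetric spaces, the coefficient systems and the operators $\Box$ and $D$ on the two sides. It sends $c_\sigma$ to $\pm c'_\sigma$ and $\gamma\tilde c_\sigma$ to $\pm\Theta(\gamma)\tilde c'_\sigma$, with signs independent of $\gamma$.

Let $\iota\nu=\sigma$. Then $\theta$ sends $\mathbf v_\sigma$ to $\zeta\mathbf v'_\sigma$ and $\gamma\tilde{\mathbf v}_\sigma$ to $\zeta\,\Theta(\gamma)\tilde{\mathbf v}'_\sigma$, where
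\[
\zeta=\Big(\frac{\iota\sqrt{\nu\Delta_2}}{b\,\iota\sqrt{\nu\Delta_1}}\Big)^{n_\nu}=\pm1 .
\]
The two factors $\zeta$ cancel in the pairing. Hence $O_\sigma(\gamma)=\pm O'_\sigma(\Theta\gamma)$, with one sign for all $\gamma$, $\iota$, $t$ and bump functions. Together with the equivariance of $O'_\sigma$, this proves the second assertion.

By (c), every place $w$ of $L$ above $\sigma$ splits in both $E$ and $E'$. By \eqref{conj}, the two components of $\psi$ above $w$ are equal, say to $\mu_w$. So $\rho_w=\mu_w\oplus\mu_w$, and the two components of $\psi'$ above $w$ are also $\mu_w$. Thus there is a single character $\mu$ of $L_\sigma^\times$ with
\[
\psi_\sigma=\mu\circ\N_{E/L},\qquad\psi'_\sigma=\mu\circ\N_{E'/L}.
\]
For $\gamma=m\cdot1$ and $\Theta\gamma=m'\cdot1$, we get $\psi_\sigma(m)=\mu(q(\gamma)/q(1))$ and $\psi'_\sigma(m')=\mu(q'(\Theta\gamma)/q'(1))$. The ratio of these two numbers is constant, and the first assertion follows.
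\end{proof}

\end{document}
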